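\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,stmaryrd}
\usepackage[shortlabels]{enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ii}[1]{\llbracket #1\rrbracket}
\newcommand{\cc}{\mathsf{c}}

\title{The odometer in activated random walk up to criticality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study activated random walk on $\Z$ started from i.i.d.-Bernoulli$(\rho)$ particles. At every subcritical density we find the exact constant in the stretched exponential tail of the odometer. We show that the expected odometer is $(\rho_c-\rho)^{-3+o(1)}$ as $\rho\nearrow\rho_c$, which proves a conjecture of Johnson and Richey, and that the system does not fixate at $\rho=\rho_c$.
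\end{abstract}

\section{Introduction}

Activated random walk (ARW) is a particle system introduced as a model of self-organized criticality \cite{DRS,Rolla}. Active particles perform independent simple random walks. One that has a site to itself falls asleep at rate $\lambda\in(0,\infty)$, and it stays put until another particle arrives. The \emph{odometer} $m(x)$ counts the jumps and attempts to sleep made at $x$ over all time. For an ergodic configuration of active particles with density $\rho$, there is a critical value $\rho_c=\rho_c(\lambda)$ such that $m$ is finite (the system \emph{fixates}) if $\rho<\rho_c$ and infinite if $\rho>\rho_c$ \cite{RS,RSZ}. We work on $\Z$, where $\rho_c<1$ for all $\lambda$ \cite{HRR}.

The one-dimensional theory has advanced quickly since the proof of the density conjecture by Hoffman, Johnson, and Junge \cite{HJJ}, and the second proof by Forien \cite{Forien}. Write $\P_\rho$ and $\E_\rho$ for the law and expectation with i.i.d.-Bernoulli$(\rho)$ active particles. Improving in dimension one on a bound of Sidoravicius and Teixeira \cite{ST}, Johnson and Richey \cite{JR} proved that
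\[
Ce^{-c\sqrt n}\le \P_\rho(m(0)\ge n)\le C'e^{-c'\sqrt n}
\]
for each $\rho<\rho_c$. Their constants do not match, and their method gives no control of the bounds uniformly as $\rho\nearrow\rho_c$. Our first result identifies the rate.

\begin{theorem}\label{thm:rate}
Let $\lambda>0$ and $0<\rho<\rho_c$, and let $z$ be the unique solution in $(1,\infty)$ of
\begin{equation}\label{eq:z}
\rho(1-\rho_c)(z-1)=(1-\rho)\log(1-\rho+\rho z).
\end{equation}
Then as $n\to\infty$,
\[
\P_\rho\bigl(m(0)\ge n\bigr)=e^{-(\kappa+o(1))\sqrt n},
\qquad\text{where}\quad
\kappa=\sqrt{\frac{8}{1+\lambda}\log\frac{z^{\rho_c}}{1-\rho+\rho z}}.
\]
\end{theorem}

Put $\delta=\rho_c-\rho$. A Taylor expansion gives $\kappa\sim 4\delta^{3/2}/\bigl(\rho_c(1-\rho_c)\sqrt{3(1+\lambda)}\bigr)$ as $\delta\to0$. This suggests that the odometer has size $\delta^{-3}$, but to prove it one needs bounds that are uniform in $\rho$.

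\begin{theorem}\label{thm:uniform}
For any $\lambda,\epsilon>0$ there are $c,C>0$ such that for all $\rho\in[\rho_c/2,\rho_c)$,
\begin{align*}
\P_\rho\bigl(m(0)\ge n\bigr)&\le C\exp\bigl(-c\,\delta^{3/2+\epsilon}\sqrt n\bigr)&&\text{for all $n$,}\\
\P_\rho\bigl(m(0)\ge n\bigr)&\ge c&&\text{for all $n\le\delta^{-3+\epsilon}$.}
\end{align*}
\end{theorem}

Summing over $n$ proves the conjecture of \cite{JR} that the expected odometer diverges at $\rho_c$, and gives the critical exponent:

\begin{corollary}
For any $\lambda,p>0$, we have $\E_\rho[m(0)^p]=(\rho_c-\rho)^{-3p+o(1)}$ as $\rho\nearrow\rho_c$.
\end{corollary}

At $\rho_c$ itself the system is expected to stay active \cite[Section~1.3]{Rolla}. This was known for totally asymmetric walks \cite{CRS}, and it is listed as open for symmetric walks in \cite{JR,explosive}.

\begin{theorem}\label{thm:critical}
For any $\lambda>0$, start ARW on $\Z$ from an i.i.d.\ configuration of active particles with mean $\rho_c$ and finite variance. Then a.s.\ $m(x)=\infty$ for all $x$.
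\end{theorem}

The estimate behind Theorem~\ref{thm:uniform} also applies to driven-dissipative ARW on $\ii{1,n}$. Let $S_n$ be the number of particles in its stationary state. Johnson, Junge, and Meisel \cite{JJM} define a fluctuation exponent for $|S_n-\rho_cn|$ and raise the problem of bounding it strictly below~$1$. We show that it is at most $1/2$.

\begin{theorem}\label{thm:stationary}
For any $\lambda,\epsilon,k>0$, we have $\P\bigl(|S_n-\rho_cn|>n^{1/2+\epsilon}\bigr)=O(n^{-k})$.
\end{theorem}

We expect that $\E_\rho[m(0)]$ is within constant factors of $\delta^{-3}$, but we have not removed the $\epsilon$ from Theorem~\ref{thm:uniform} (see Remark~\ref{rmk:obstacle}).

Our framework is a relaxed form of the layer percolation of \cite{HJJ}, from which we take cells, infection, superadditivity, and greedy paths. As in \cite{JR}, we bound $m(0)$ from above by pasting two paths at the origin, and from below by ruling out all small odometers. Playing the Gaussian fluctuations of the initial configuration against the capacity of an interval is also the idea behind nonfixation at criticality in \cite{CRS} and, for the divisible sandpile, in \cite{LMPU}. The martingale and subadditivity arguments of Section~\ref{sec:conc} follow the pattern of Kesten \cite{Kesten93} and Alexander \cite{Alexander} in first-passage percolation. Union bounds over the possible inflows to an interval are used in \cite{HJJ,JJM}.

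\subsection{Notation}
We write $\ii{a,b}=[a,b]\cap\Z$ and drop the subscript from $\P_\rho$ and $\E_\rho$. The initial configuration is $\sigma$, and $Z_x=\sigma(1)+\dots+\sigma(x)$. Constants may always depend on $\lambda$. Events indexed by $n$ hold \emph{with high probability} (w.h.p.) if they fail with probability $O(n^{-k})$ for every $k$. This notion survives union bounds over polynomially many events.

\section{Setup}\label{sec:setup}

We use the sitewise representation \cite[Section~2]{Rolla}. Each site $x$ has a stack of i.i.d.\ instructions $I_x(1),I_x(2),\dots$, equal to \texttt{sleep} with probability $\lambda/(1+\lambda)$ and otherwise equally likely to be \texttt{left} or \texttt{right}. To topple a site holding an active particle is to execute its next instruction. The odometer $m$ is the increasing limit of the odometers that stabilize finite sets. For i.i.d.\ $\sigma$, it is either a.s.\ finite everywhere or a.s.\ infinite everywhere \cite[Theorem~2.7]{Rolla}.

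Extend each stack by setting $I_x(0)=\texttt{left}$ and placing further i.i.d.\ instructions at negative positions. Define $L_x\colon\Z\to\Z$ by $L_x(0)=0$ and $L_x(j)-L_x(j-1)=\mathbf 1\{I_x(j)=\texttt{left}\}$, and define $R_x$ likewise for \texttt{right}. We call the least $j$ with $L_x(j)=\ell$ the position of \emph{left instruction number $\ell$}. The left instructions cut the stack into i.i.d.\ segments. The number of right instructions in a segment is geometric, with mean $1$ and generating function $1/(2-w)$.

Let $\sigma\colon\Z\to\Z$. A \emph{path} on $\ii{a,b}$ consists of positions $u(a+1),\dots,u(b)\in\Z$ and two integers $r_a,\ell_b$, called its \emph{inflows}, subject to the following condition. Put $r_x=R_x(u(x))$ and $\ell_{x-1}=L_x(u(x))$ for $a<x\le b$, and let $s_x=\ell_x-r_x$. We require
\begin{equation}\label{eq:path}
\sigma(x)+s_x-s_{x-1}\le\mathbf 1\{I_x(u(x))=\texttt{sleep}\}\qquad\text{for }a<x\le b.
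\end{equation}
Paths on infinite intervals are defined in the same way. A path is \emph{nonnegative} if its positions are. Here $s_x$ is the net flow from $x+1$ to $x$, so the left side of \eqref{eq:path} is the number of particles that $u$ leaves at $x$. Unlike \cite{HJJ}, we let this number be negative.

A stabilizing odometer satisfies \eqref{eq:path} with equality. In particular, $m$ is a nonnegative path on $\Z$ whenever it is finite. Conversely, the least-action principle holds for paths:

\begin{lemma}\label{lem:lap}
Let $\sigma$ be a configuration of active particles. A nonnegative path on $\ii{a,b}$ with nonnegative inflows dominates the odometer stabilizing $\ii{a+1,b}$. A nonnegative path on $\Z$ dominates $m$.
\end{lemma}
\begin{proof}
In a legal toppling sequence, consider the first toppling that would exceed $u$, say at $x$. Just before it, $x$ has executed exactly $u(x)$ instructions, and it has received no more particles than it does under $u$. Since $x$ is occupied, \eqref{eq:path} shows that it holds exactly one particle and that its last instruction was \texttt{sleep}. No particle has left $x$ since that instruction, so this particle fell asleep and has not been visited. Hence the toppling is illegal.
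\end{proof}

We call $(r_x,s_x)$ the \emph{cell} of the path at step $x$, with \emph{column} $r_x$ and \emph{row} $s_x$. A path on $\ii{a,b}$ \emph{starts from} $(r,s)$ if $r_a=r$ and $s_a\le s$. If also $\ell_b=r'+s'$ and $s_b\ge s'$, we say that $(r,s)_a$ \emph{infects} $(r',s')_b$.

Lowering an inflow preserves \eqref{eq:path}. It follows that paths can be concatenated and that infection is transitive. The pointwise minimum of two paths with the same inflows is also a path, since at each site it agrees with one of them and receives no more particles than that one does.

To locate paths we compare them with simpler objects. Given a column $\bar r_a$ and integers $t_a,t_{a+1},\dots$, the \emph{guide} with rows $(t_x)$ is defined recursively. Set $\bar\ell_x=\bar r_x+t_x$, let $\bar u(x+1)$ be the position of left instruction number $\bar\ell_x$ at site $x+1$, and set $\bar r_{x+1}=R_{x+1}(\bar u(x+1))$.

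\begin{lemma}\label{lem:guide}
Consider a guide on $\ii{a,b}$.
\begin{enumerate}[(a)]
\item If a path has $r_a\ge\bar r_a$ and $s_x\ge t_x$ for $a\le x<b$, then $u\ge\bar u$ and $r_x\ge\bar r_x$ throughout. If it has $r_a\le\bar r_a$ and $s_x<t_x$ for $a\le x<b$, then $u<\bar u$ and $r_x\le\bar r_x$ throughout.
\item Suppose that $\bar r_a$ and each $t_x$ are determined by $\sigma$ and the stacks at sites up to $a$ and $x$, respectively. Then the recentered stacks $I_x(\bar u(x)+\cdot)$, $x>a$, have the law of the original ones and are independent of $\sigma$ and the stacks up to $a$. Subtracting the guide maps the paths for $\sigma$ bijectively to the paths in the recentered stacks for the configuration $\sigma(x)+t_x-t_{x-1}$.
\item If $\bar r_a$ and the rows are deterministic, $|\bar r_a|+\sum_{x=a}^b|t_x|\le W$, and $0<y\le W$, then
\[
\P\Bigl(\max_{a\le x\le b}\Bigl|\bar r_x-\bar r_a-\sum_{i=a}^{x-1}t_i\Bigr|>y\Bigr)\le 2\exp\Bigl(-\frac{cy^2}{(b-a)W}\Bigr).
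\]
\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) follows by induction, as $L_x$ and $R_x$ are nondecreasing. For (b), note that $\bar\ell_{x-1}$ is determined by $\sigma$ and the stacks before $x$, and that recentering shifts the i.i.d.\ segments at $x$ by this amount. Subtracting the guide replaces $s_x$ by $s_x-t_x$ in \eqref{eq:path}.

For (c), the increment $\bar r_{x+1}-\bar\ell_x$ is, up to sign, a sum of $|\bar\ell_x|$ independent centered geometric variables. Until the deviation first exceeds $y$ we have $|\bar\ell_x|\le2W$, so the increment has conditional moment generating function at most $e^{C\theta^2W}$ for $|\theta|\le1/2$. Apply Doob's inequality with $\theta$ a small multiple of $y/((b-a)W)$.
\end{proof}

With $\sigma\equiv0$, let $X_n$ be the highest row at step $n$ infected by $(0,0)_0$. Since $u\equiv0$ is a path and rows increase by at most one per step, $0\le X_n\le n$. A path attaining $X_n$ has $x-n\le s_x\le x$.

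For general $\sigma$, write the highest row at step $a+n$ infected by $(r,s)_a$ as $s-(Z_{a+n}-Z_a)+X$, and call $X$ the \emph{gain} from this cell over $n$ steps. By Lemma~\ref{lem:guide}(b), applied with rows $s-(Z_x-Z_a)$, the gain is distributed as $X_n$ and is independent of $\sigma$ and the stacks up to $a$. Concatenation therefore gives $X_{n+k}\ge X_n+X_k'$, where $X'_k$ is a copy of $X_k$ independent of $X_n$. Hence
\[
\rho_*:=\lim_{n\to\infty}\frac{\E X_n}{n}=\sup_n\frac{\E X_n}{n}\in(0,1].
\]
We will see in Section~\ref{sec:upper} that $\rho_*=\rho_c$.

\section{Proofs}

Nonfixation at density $\rho_*$ needs only superadditivity, and we prove it first. We then establish two estimates on gains. The first is that $X_n$ lies within $n^{1/2+o(1)}$ of $\rho_*n$, which is what makes our bounds uniform in $\rho$. The second is that gains fall linearly short of $\rho_*n$ only with superexponentially small probability. A large odometer must therefore be caused by an excess of particles together with a bias in the jumps. We compute the cost of these with an exponential martingale for a guide. The martingale gives the upper bound in Theorem~\ref{thm:rate}, and the associated change of measure gives the lower bound.

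\subsection{Nonfixation at criticality}

Call $n$ \emph{good} if $\P(X_n\le\rho_*n+\sqrt n)\ge1/8$, and let $V_n=(\rho_*n-X_n)_+$.

\begin{lemma}\label{lem:good}
If none of $n,2n,\dots,2^kn$ is good, then $\E V_n^3\ge\frac12(1.02)^kn^{3/2}$. In particular, infinitely many integers are good.
\end{lemma}
\begin{proof}
Suppose $N$ is not good. Then $\P(V_N>0)\le1/8$, and H\"older's inequality gives $\E V_N\,\E V_N^2\le\frac18\E V_N^3$. Since $V_{2N}$ is at most a sum of two independent copies of $V_N$, we get $\E V_{2N}^3\le2.75\,\E V_N^3$. Also, $\E X_N\le\rho_*N$ gives
\[
\E V_N\ge\E(X_N-\rho_*N)_+\ge\tfrac78\sqrt N,
\]
so $\E V_N^3\ge\frac12N^{3/2}$. Thus $2.75^k\,\E V_n^3\ge\frac12(2^kn)^{3/2}$, and $2^{3/2}/2.75>1.02$.
\end{proof}

\begin{proposition}\label{prop:critical}
If $\sigma$ is i.i.d.\ with mean $\rho_*$ and finite positive variance, then $m\equiv\infty$ a.s.
\end{proposition}
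\begin{proof}
Suppose instead that $m$ is a.s.\ finite, and let $K=\lceil\sqrt n\rceil$. With probability tending to one, $m(1)$ and $m(n)$ are at most $K$. In that case $m$, with its left inflow lowered to $0$, is a path on $\ii{0,n}$ that starts from $(0,K)$ and has $s_n\ge-K$. Hence $Z_n\le X+2K$, where $X$ is the gain from $(0,K)_0$.

But $X$ is independent of $\sigma$. By the central limit theorem, the event $\{X\le\rho_*n+K,\ Z_n>\rho_*n+3K\}$ has probability bounded away from zero along the good $n$. This is a contradiction.
\end{proof}

\subsection{Concentration of the gain}\label{sec:conc}

In this section and the next, $\sigma\equiv0$ unless stated otherwise. For $\chi\in[1/2,1]$, let $\mathrm H(\chi)$ be the statement that for every $\epsilon>0$, w.h.p.\ $|X_n-\rho_*n|\le n^{\chi+\epsilon}$. Clearly $\mathrm H(1)$ holds, and we will lower the exponent step by step. Let
\[
Y_n=\min\ \max_{0\le x\le n}|s_x-\rho_*x|\le n,
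\]
where the minimum is over paths on $\ii{0,n}$ starting from $(0,0)$.

\begin{lemma}\label{lem:straight}
If $\mathrm H(\chi)$ holds, then for every $\epsilon>0$, w.h.p.\ $Y_n\le n^{\chi+\epsilon}$.
\end{lemma}
\begin{proof}
Take a path attaining $X_n$. Its rows lie in $[-n,n]$, so by Lemma~\ref{lem:guide}(a,c) its columns lie in $[-2n^2,2n^2]$ w.h.p. Let $D=n^{\chi+\epsilon}/2$. By a union bound, w.h.p.\ the gain over any $k\le n$ steps, from any such cell at any step in $\ii{0,n}$, is within $D$ of $\rho_*k$. (This is automatic for $k\le D$.) Then
\[
\rho_*x-2D\le X_n-\rho_*(n-x)-D\le s_x\le\rho_*x+D.\qedhere
\]
\end{proof}

The next lemma shows that infection across a block is deterministic up to a small error. Given $n$, let $\tau=n^{1/(\chi+1/2)}$ and
\[
\mathcal W=\{(r,s):20n^2\le r\le30n^2,\ |s|\le2n\}.
\]
For a block length $T$ and cells $\cc=(r,s)$ and $\cc'=(r',s')$, put
\[
\Delta(\cc,\cc')=\min\Bigl(s+\frac{\rho_*T}2-\frac{r'-r}{T},\ \ \frac{r'-r}{T}-s'+\frac{\rho_*T}{2}\Bigr).
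\]

\begin{lemma}\label{lem:cone}
Assume $\mathrm H(\chi)$. Let $0<\epsilon<1/4$, $\tau\le T\le2\tau$, and $D=\lceil T^\chi n^\epsilon\rceil$. Then w.h.p., for all $\cc,\cc'\in\mathcal W$:
\begin{enumerate}[(a)]
\item if $\cc_0$ infects $\cc'_T$, then $\Delta(\cc,\cc')\ge-3D$;
\item if $\Delta(\cc,\cc')\ge4D$, then $\cc_0$ infects $\cc'_T$.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $T\le2n$, $D=o(n)$, and $n^{1+\epsilon}\sqrt T\le DT=o(n^2)$. By Lemma~\ref{lem:guide}(c), a given guide with initial column $O(n^2)$ and rows $O(n)$ has deviation at most $DT$ on $\ii{0,T}$ w.h.p. We use only polynomially many guides below. Errors of order $n$ in a column are negligible next to $DT$.

All paths we consider start in a column between $19n^2$ and $31n^2$ and have rows in $[-5n,5n]$. By comparison with guides of constant row, their columns stay in $[8n^2,42n^2]$ and their positions are positive.

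(a) A union bound shows that w.h.p.\ all gains over $k\le T$ steps from cells in this range are at most $\rho_*k+D$. A path by which $\cc$ infects $\cc'$ then has
\[
s'-\rho_*(T-x)-D\le s_x\le s+\rho_*x+D.
\]
Comparing it with the guides whose rows are these two bounds, rounded outward, gives
\[
T\bigl(s'-\rho_*T/2-2D\bigr)-O(n)\le r_T-r\le T\bigl(s+\rho_*T/2+2D\bigr)+O(n).
\]
Since $r'-r_T=s_T-s'=O(n)$, this proves (a).

(b) By Lemmas~\ref{lem:straight} and~\ref{lem:guide}(b), w.h.p.\ every cell $(r,s)$ with $19n^2\le r\le31n^2$ and $|s|\le2n$ starts a path whose rows are within $D$ of $s+\rho_*x$. By comparison with a guide, this path has positive positions and
\[
\ell_T\ge r+T(s+\rho_*T/2-3D).
\]
The existence of a path with these last two properties depends only on the instructions at positive positions. Their law is invariant under reflecting the block and exchanging \texttt{left} with \texttt{right}, which exchanges $r$ with $\ell$ and negates rows. So w.h.p.\ for every $\cc'\in\mathcal W$ there is also a path with $\ell_T=r'+s'$, $s_T\ge s'$, and
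\[
r_0\ge r'+s'-T(s'-\rho_*T/2+3D).
\]
If $\Delta(\cc,\cc')\ge4D$, the path from $\cc$ has $\ell_T\ge r'+DT\ge r'+s'$, and the path to $\cc'$ has $r_0\ge r+s'+DT\ge r$. Lower these inflows so that both paths have inflows $r$ and $r'+s'$, and take the minimum of the two paths. It has $s_0\le s$ because the first path does, and $s_T\ge s'$ because the second does.
\end{proof}

\begin{proposition}\label{prop:conc}
The statement $\mathrm H(1/2)$ holds.
\end{proposition}
\begin{proof}
We show that $\mathrm H(\chi)$ with $\chi=\frac12+\eta>\frac12$ implies $\mathrm H(\chi')$ with $\chi'=\frac12+\frac{\eta}{1+\eta}$. Iterating from $\chi=1$ gives exponents decreasing to $1/2$, which suffices. Note that $\tau=o(n)$.

Let $X$ be the gain over $n$ steps from $(25n^2,0)_0$, and let $M_x$ be its conditional expectation given the stacks up to $x$. Let $\zeta_x$ be the set of cells at step $x$, in row at least $x-n$, that are infected by the starting cell. By Lemma~\ref{lem:guide}(a,c), w.h.p.\ all their columns are within $2n^2$ of $25n^2$.

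For a finite set of cells $\zeta$, let $F_j(\zeta)$ be the expectation of the highest row that it infects $j$ steps later. Then $M_x=F_{n-x}(\zeta_x)$. The function $F_j$ is increasing, and by Lemma~\ref{lem:guide}(b),
\begin{equation}\label{eq:shift}
F_j\bigl(\zeta+(r,s)\bigr)=F_j(\zeta)+s.
\end{equation}

Divide $\ii{0,n}$ into blocks with lengths in $[\tau,2\tau]$. Consider one of them, $\ii{a,b}$, with $T=b-a$ and $D$ as in Lemma~\ref{lem:cone}. Let $O$ be the set of cells $\cc'$ in row at least $b-n$ such that $\Delta(\cc,\cc')\ge-3D$ for some $\cc\in\zeta_a$, and let $O'=O-(7DT,14D)$. This translation increases $\Delta(\cc,\cdot)$ by exactly $7D$.

The rows of $O$ are at most $n+6D$, and its columns are within $o(n^2)$ of those of $\zeta_a$. So w.h.p.\ $\zeta_a$, $\zeta_b$, $O$, and $O'$ all lie in $\mathcal W$. Every cell of $\zeta_b$ is infected by a cell of $\zeta_a$. Thus Lemma~\ref{lem:cone} shows that w.h.p.\ $\zeta_b\subseteq O$ and every cell of $O'$ is infected by the starting cell. By \eqref{eq:shift},
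\[
F_{n-b}(O)-14D\le M_b\le F_{n-b}(O)\qquad\text{w.h.p.}
\]
The set $O$ is determined by the stacks up to $a$, and $0\le M_b\le n$. It follows that $\|M_b-M_a\|_p\le30D$ for each $p\geq2$ and large $n$. Burkholder's inequality gives
\[
\|X_n-\E X_n\|_p\le C_p\sqrt{n/\tau}\;\tau^\chi n^\epsilon=C_p\,n^{\chi'+\epsilon}.
\]
Hence for every $\epsilon>0$, w.h.p.\ $|X_n-\E X_n|\le n^{\chi'+\epsilon}$.

It remains to bound $\rho_*n-\E X_n$. A path attaining $X_{n^2}$ w.h.p.\ has all its cells in $[-2n^4,2n^4]\times[-n^2,n^2]$. By a union bound, w.h.p.\ no gain over $n$ steps from such a cell exceeds $\E X_n+n^{\chi'+\epsilon}$. Thus for large $n$,
\[
\frac{\E X_{n^2}}{n^2}\le\frac{\E X_n}{n}+2n^{\chi'+\epsilon-1}.
\]
Take $\epsilon<1-\chi'$ and sum this inequality along $n,n^2,n^4,\dots$. We get $0\le\rho_*n-\E X_n\le Cn^{\chi'+\epsilon}$, which proves $\mathrm H(\chi')$.
\end{proof}

\subsection{Lower deviations of the gain}

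Let $\mathcal A(\rho',t)$ be the event that some infinite path starting from $(0,0)_0$ has $s_x\ge\rho'x-t$ for all $x\ge0$.

\begin{proposition}\label{prop:lower}
Let $0<\rho'<\rho_*$ and $t\ge0$.
\begin{enumerate}[(a)]
\item For every $\theta>0$, we have $\P(\mathcal A(\rho',t)^c)\le C_0e^{-\theta t}$ with $C_0=C_0(\lambda,\rho',\theta)$.
\item For every $\epsilon>0$ there is $c=c(\lambda,\epsilon)>0$ such that this bound holds with $C_0=e$ and $\theta=c(\rho_*-\rho')^{1+\epsilon}$.
\end{enumerate}
\end{proposition}

For (a) we use the \emph{$B$-greedy path}. It is built by concatenating pieces of $B$ steps, each attaining the gain from the last cell of the previous piece. The final rows $G_i$ of the pieces form a random walk with steps distributed as $X_B$, and the rows of the $i$th piece are within $B$ of $G_{i-1}$. Define
\[
\psi_n(\theta)=\frac1n\log\E e^{\theta(\rho_*n-X_n)}.
\]
For $\theta\ge0$, this is nonnegative by Jensen's inequality, and $n\psi_n(\theta)$ is subadditive. So $\psi_n$ converges to a convex function $\psi\ge0$ with $\psi(0)=0$.

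The next lemma is analogous to the superexponential upper tail of first-passage times \cite{Kesten86}. If the greedy path is slow, a second path can run beneath it through instructions that it never examined.

\begin{lemma}\label{lem:psi}
We have $\psi(\theta)=0$ for all $\theta>0$.
\end{lemma}
\begin{proof}
If not, choose $\theta>0$ at which $\psi$ is differentiable with $\beta:=\psi'(\theta)>0$. Let $\eta=\beta/50$, and fix $B'$ with $\E X_{B'}\ge(\rho_*-\eta)B'$. Take $B$ large, and let $n=kB$ be a much larger multiple of $BB'$. The constants $c>0$ below do not depend on $B$ or $n$.

\emph{The first path.} Run the $B$-greedy path from $(0,0)_0$. Accompany its $i$th piece by the guide that has the same initial column and constant row $G_{i-1}-B$. Every path attaining the gain in this block lies above the guide, by Lemma~\ref{lem:guide}(a). So the piece can be chosen as a function of the instructions at positive positions of the stacks recentered along the guide. In particular, these instructions determine the amount $v_i\ge0$ by which its final column exceeds that of the guide.

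Together these guides form a single guide from column $0$. Its row is $t_x=G_{i-1}-B$ for $(i-1)B\le x<iB$, except that $v_{i-1}$ is added at $x=(i-1)B$, with $v_0=0$. Put $t_n=G_k$. Lemma~\ref{lem:guide}(b) applies to this guide. Hence the instructions at negative positions of the recentered stacks have their usual law and are independent of all the $G_i$ and $t_x$.

Let $\widetilde\P$ be $\P$ tilted by $e^{-\theta G_k}$. The tilt preserves this independence and this law, and
\begin{equation}\label{eq:tilt}
e^{n\psi_n(\theta)}=e^{n\psi_B(\theta)}\,\widetilde\E e^{-\theta(X_n-G_k)},\qquad X_n\ge G_k.
\end{equation}
Choose $\xi\in(0,\theta)$ with $|\psi(\theta\pm\xi)-\psi(\theta)\mp\xi\beta|\le\xi\eta/4$. For large $B$, the same holds for $\psi_B$ with bound $\xi\eta/2$. Since
\[
\widetilde\E e^{\pm\xi(\rho_*iB-G_i)}=e^{iB(\psi_B(\theta\pm\xi)-\psi_B(\theta))},
\]
Chernoff's bound shows that outside an event of $\widetilde\P$-probability $2ne^{-cn}$, we have $|G_i-(\rho_*-\beta)iB|\le\eta n$ for all $i\le k$. In that case
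\begin{equation}\label{eq:slow}
t_x\ge(\rho_*-\beta)x-2\eta n\quad\text{for all }x\le n,\qquad G_k\le(\rho_*-\beta+\eta)n.
\end{equation}

\emph{The second path.} Form new stacks $\hat I$ from the recentered ones by resampling all instructions at positive positions. Under $\widetilde\P$, they have the usual law and are independent of the $G_i$ and $t_x$. Let $d=\lceil3\beta n/4\rceil$. In $\hat I$, with configuration $t_x-t_{x-1}$, run the $B'$-greedy path from $(0,-d-t_0)$, and write its rows as $s_x-t_x$. By Lemma~\ref{lem:guide}(b) and Hoeffding's inequality,
\[
|s_x+d-\rho_*x|\le2\eta n\qquad\text{for all }x\le n,
\]
outside an event of probability $Cne^{-cn}$. Together with \eqref{eq:slow}, this gives
\[
s_x-t_x<\hat t_x:=\lceil\beta(x-0.65n)\rceil.
\]

Consider the guide in $\hat I$ from column $0$ with rows $\hat t_x$. It has $\bar\ell_x\le0$ for $x\le n/2$, since its rows are negative there. For $n/2\le x\le n$ we have $\sum_{i\le x}\hat t_i\le-\beta n^2/20$. So by Lemma~\ref{lem:guide}(c), it has $\bar\ell_x\le0$ there as well, outside an event of probability $2e^{-cn}$.

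By Lemma~\ref{lem:guide}(a), the second path then uses only negative positions, so it is a path in the recentered stacks. Adding back the first guide yields a path in the original stacks that starts from $(0,0)$ and ends in row
\[
s_n\ge\rho_*n-d-2\eta n\ge G_k+\beta n/6.
\]
The last expectation in \eqref{eq:tilt} is therefore at most $Cne^{-cn}$. Letting $n\to\infty$ gives $\psi(\theta)\le\psi_B(\theta)-c$, and letting $B\to\infty$ gives a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lower}]
(a) By Lemma~\ref{lem:psi}, we can choose $B$ with $\psi_B(\theta)\le\theta(\rho_*-\rho')$. Then $e^{\theta(\rho'iB-G_i)}$ is a supermartingale. By the maximal inequality, the $B$-greedy path witnesses $\mathcal A(\rho',t)$ with probability at least $1-e^{-\theta(t-2B)}$.

(b) Let $0<\epsilon<1/4$. Choose an integer $K$ with $eK^{-2\epsilon}\le1/2$. By Proposition~\ref{prop:conc} and Lemma~\ref{lem:straight}, there is $n_0$ such that $K(Kn)^{-1/2-\epsilon}\E Y_n\le1/2$ for $n\ge n_0$. Put $\theta_n=n^{-1/2-\epsilon}/n_0$.

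We claim that $\E e^{\theta_nY_n}\le e$ for all $n$ of the form $K^jn_0$. This is clear for $j=0$. By concatenation, $Y_{Kn}$ is at most a sum of $K$ independent copies of $Y_n$. Using $e^{ay}\le1+ay+a^2e^y$ for $y\ge0$ and $a=\theta_{Kn}/\theta_n\le1$, we get inductively
\[
\E e^{\theta_{Kn}Y_{Kn}}\le\bigl(1+\theta_{Kn}\E Y_n+eK^{-1-2\epsilon}\bigr)^K\le e.
\]

Let $B$ be the least integer of this form with $\theta_B(\rho_*-\rho')B\ge1$. Then $\theta_B\ge c(\rho_*-\rho')^{(1+2\epsilon)/(1-2\epsilon)}$. Concatenate paths attaining independent copies $Y^{(1)},Y^{(2)},\dots$ of $Y_B$. In the $k$th block,
\[
\theta_B(\rho'x-s_x)\le1+\sum_{i\le k}\bigl(\theta_BY^{(i)}-1\bigr).
\]
The exponential of the sum is a supermartingale, so $\P(\mathcal A(\rho',t)^c)\le e^{1-\theta_Bt}$. As $\epsilon$ is arbitrary, (b) follows.
\end{proof}

\subsection{Upper bounds on the tail}\label{sec:upper}

Now let $\sigma$ be i.i.d.-Bernoulli$(\rho)$. For $\rho<\rho'\le\rho_*$, define
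\[
\alpha(y)=\rho'\log y-\log(1-\rho+\rho y),\qquad A(z)=\int_1^z\alpha(y)\,dy.
\]
Given $z_0>1$, $\gamma>0$, and a guide on the positive half-line, put
\begin{equation}\label{eq:N}
z_x=z_0-\frac x\gamma,\qquad w_x=\frac{z_{x+1}}{z_x},\qquad
\mathcal N_x=w_x^{\bar r_x}z_x^{-t_x}=w_x^{\bar\ell_x}z_{x+1}^{-t_x}.
\end{equation}

\begin{lemma}\label{lem:mart}
Suppose $A(z_0)>0$, and let $J=2\sqrt{UA(z_0)/z_0}$ for a positive integer $U$. The guide with $\bar r_0=U$ and rows $t_x=t_0+\lfloor\rho'x\rfloor-Z_x$ satisfies
\[
\P\bigl(\bar\ell_x<0\text{ for some }x\ge0\bigr)\le\frac{z_0^4(J+1)}{A(z_0)}\,z_0^{-t_0}e^{-J}.
\]
\end{lemma}
\begin{proof}
Fix $a\ge0$ and take $\gamma=(a+1)/(z_0-1)$, so that $z_{a+1}=1$. Let $e_x=\lfloor\rho'x\rfloor-\lfloor\rho'(x-1)\rfloor$. Since $z_x$ is linear in $x$, we have $2-w_{x+1}=1/w_x$. Hence, for $x<a$ and on the event $\bar\ell_x\ge0$, the conditional expectation of $\mathcal N_{x+1}$ given $\sigma$ and the stacks up to $x$ is
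\[
w_x^{\bar\ell_x}z_{x+1}^{-t_x-e_{x+1}}(1-\rho+\rho z_{x+1})=\mathcal N_x\,e^{-\alpha(z_{x+1})}z_{x+1}^{\rho'-e_{x+1}}.
\]
Summation by parts gives $\sum_{x=1}^a(\rho'-e_x)\log z_x\le\log z_0$. The total variation of $\alpha$ on $[1,z_0]$ is at most $2\log z_0$, so $\sum_{x=1}^a\alpha(z_x)\ge\gamma A(z_0)-2\log z_0$.

If $\bar\ell_a<0$, then $\mathcal N_a=w_a^{\bar\ell_a}\ge1$. So the probability that $a$ is the first step with $\bar\ell_a<0$ is at most
\[
z_0^3\,\mathcal N_0\,e^{-\gamma A(z_0)}\le z_0^{3-t_0}\exp\Bigl(-\frac U{\gamma z_0}-\gamma A(z_0)\Bigr).
\]
The exponential is at most both $e^{-J}$ and $e^{-(a+1)A(z_0)/z_0}$. The sum over $a$ of the smaller of these is at most $z_0(J+1)e^{-J}/A(z_0)$.
\end{proof}

\begin{proposition}\label{prop:tail}
Suppose that $\P(\mathcal A(\rho',t)^c)\le C_0e^{-\theta t}$ for all $t\ge0$, with $C_0\ge1$. Let $0<\eta\le1/2$, and let $z_0>1$ satisfy $A(z_0)>0$ and $q:=\log z_0\le\eta\theta$. Define $J$ as above with $U=\lfloor(1-\eta)n/(2+2\lambda)\rfloor\ge1$, and let $\Pi=C_0+z_0^5(J+1)/A(z_0)$. Then
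\[
\P(m(0)\ge n)\le(2J/q+3)(z_0\Pi)^2e^{-2(1-\eta)J}+Ce^{-cn},
\]
where $c,C>0$ depend only on $\lambda$ and $\eta$.
\end{proposition}
\begin{proof}
Condition on the stack at $0$. Outside an event of probability $Ce^{-cn}$, both $R_0(n-1)$ and $L_0(n-1)$ are at least $U$. Let $\Phi_+$ be the least $s$ such that some infinite nonnegative path starts from $(R_0(n-1),s)_0$. Let $\Phi_-$ be its mirror image on the negative half-line. These two variables are conditionally independent.

If $\Phi_++\Phi_-\le-1$, paste the two paths together with $u(0)=n-1$. As $\sigma(0)\le1$, the result satisfies \eqref{eq:path} at $0$ as well. Lemma~\ref{lem:lap} then gives $m(0)<n$.

For an integer $s\ge-J/q$, let $t=\lceil\eta(J+qs)/q\rceil$. By Lemma~\ref{lem:guide}(b), outside an event of probability $C_0e^{-\theta t}\le C_0e^{-(J+qs)}$, some infinite path from $(R_0(n-1),s)$ has rows at least $s-t+\rho'x-Z_x$. It lies above the guide of Lemma~\ref{lem:mart} with $t_0=s-t$. So it is nonnegative unless some $\bar\ell_x$ is negative, and therefore
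\[
\P(\Phi_+>s)\le\Pi e^{-(1-\eta)(J+qs)}.
\]
This bound is trivial for $s<-J/q$, and it also holds for $\Phi_-$. Now substitute it into
\[
\P(\Phi_++\Phi_-\ge0)\le\P(\Phi_+\ge J/q)+\P(\Phi_-\ge J/q)+\sum_{|s|<J/q}\P(\Phi_+\ge s)\,\P(\Phi_-\ge-s).\qedhere
\]
\end{proof}

Let $\rho<\rho_*$. Apply Propositions~\ref{prop:tail} and~\ref{prop:lower}(a) with $\theta=q/\eta$, and then let $\eta\searrow0$ and $\rho'\nearrow\rho_*$. With $A$ now defined using $\rho'=\rho_*$, we obtain
\begin{equation}\label{eq:limsup}
\limsup_{n\to\infty}\frac{\log\P(m(0)\ge n)}{\sqrt n}\le-\sqrt{\frac{8}{1+\lambda}\,\sup_{z>1}\frac{A(z)}z}.
\end{equation}
The right side is negative, since $\alpha(1)=0$ and $\alpha'(1)=\rho_*-\rho>0$.

\begin{proof}[Proof of Theorem~\ref{thm:critical}]
By \eqref{eq:limsup}, the system fixates for $\rho<\rho_*$. Hence $\rho_*\le\rho_c<1$, and every integer-valued law with mean $\rho_*$ has positive variance. Proposition~\ref{prop:critical} applied to the Bernoulli law gives $\rho_c\le\rho_*$. So $\rho_*=\rho_c$, and the same proposition proves the theorem.
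\end{proof}

From now on we write $\rho_c$ for $\rho_*$.

\begin{proof}[Proof of Theorem~\ref{thm:rate}, upper bound]
Take $\rho'=\rho_c$, and let $\mu(y)=\rho y/(1-\rho+\rho y)$. Since $y\alpha'(y)=\rho_c-\mu(y)$,
\begin{equation}\label{eq:deriv}
z^2\,\frac{d}{dz}\frac{A(z)}z=z\alpha(z)-A(z)=\int_1^z\bigl(\rho_c-\mu(y)\bigr)\,dy.
\end{equation}
The integrand decreases from $\delta>0$ to $\rho_c-1<0$, so the integral has a unique zero $z_0>1$. Evaluating the integral shows that the equation for $z_0$ is \eqref{eq:z}. Thus $A(z)/z$ increases strictly on $[1,z_0]$ to its maximum, which equals $\alpha(z_0)$. The right side of \eqref{eq:limsup} is therefore $-\kappa$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:uniform}, upper bound]
Take $\rho'=\rho_c-\delta/2$ and $\eta=1/2$. By Proposition~\ref{prop:lower}(b), we may use $C_0=e$ and $\theta=c\delta^{1+\epsilon}\le\delta$. Let $q=\theta/2$. Hoeffding's lemma gives
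\[
\alpha(y)\ge\frac\delta2\log y-\frac18\log^2y\ge\frac\delta4\log y\qquad\text{for }1\le y\le e^q,
\]
so $A(e^q)\ge\delta q^2/8$. Proposition~\ref{prop:tail} now yields
\[
\P(m(0)\ge n)\le C(n/\delta)^C\exp\bigl(-c\,\delta^{3/2+\epsilon}\sqrt n\bigr).
\]
If $n\ge\delta^{-3-4\epsilon}$, then $\delta^{3/2+\epsilon}\sqrt n\ge n^{\epsilon/(3+4\epsilon)}$, and the prefactor can be absorbed by changing the constants. For smaller $n$ we have $\delta^{3/2+2\epsilon}\sqrt n\le1$. So the claimed bound holds for all $n$ with $2\epsilon$ in place of $\epsilon$.
\end{proof}

\subsection{Lower bounds on the tail}

\begin{proof}[Proof of Theorem~\ref{thm:rate}, lower bound]
Keep $\rho'=\rho_c$, and let $z_0$ solve \eqref{eq:z}. By \eqref{eq:deriv}, $\alpha\ge0$ on $[1,z_0]$. Fix a small $\eta>0$, and put
\[
\epsilon=\frac{\eta A(z_0)}{2z_0},\qquad U=\Bigl\lceil\frac{(1+\eta)n}{2+2\lambda}\Bigr\rceil,\qquad\gamma=\sqrt{\frac{U}{(1-\eta)z_0A(z_0)}}.
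\]
Use the notation \eqref{eq:N}, and let $a=\lfloor\gamma(z_0-1)\rfloor-1$.

Let $\mathcal B$ be the event that no nonnegative path on $\ii{0,a+1}$ has $0\le r_0\le U$ and $s_0\le0$. By \eqref{eq:path} at the origin, the net flows of $m$ into $0$ from its two neighbors sum to at most $1$, so one of them is nonpositive. Hence $m(0)\ge n$ if $\mathcal B$ and its mirror image both occur and $R_0(n),L_0(n)\le U$. By independence,
\begin{equation}\label{eq:square}
\P(m(0)\ge n)\ge(1-o(1))\,\P(\mathcal B)^2.
\end{equation}

Define a law $\Q$ by changing $\P$ at the sites $x\in\ii{1,a}$. Let $\sigma(x)$ be Bernoulli$(\mu(z_x))$, and multiply the probabilities of \texttt{left} and \texttt{right} at $x$ by $z_{x-1}/z_x$ and $z_{x+1}/z_x$, respectively. Consider the guide with $\bar r_0=U$ and rows $t_x=\lceil\rho_cx+\epsilon\gamma\rceil-Z_x$. Let $b$ be the first step with $\bar\ell_b<0$.

\emph{The guide under $\Q$.} By the law of large numbers and \eqref{eq:deriv}, uniformly in $x\le a$ and in $\Q$-probability,
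\[
t_x/\gamma=\epsilon+A(z_x)-z_x\alpha(z_x)+o(1).
\]
A segment of the stack at $x$ now has $z_{x+1}/z_{x-1}\le1$ right instructions on average. Hence $\E_\Q|\bar\ell_x|=O(\gamma^2)$, and
\[
\frac{\bar r_x}{z_xz_{x+1}}-\sum_{y<x}\frac{t_y}{z_yz_{y+1}}
\]
is a $\Q$-martingale with variance $O(\gamma^3)$ up to step $a$. By Doob's inequality and \eqref{eq:deriv}, in the same uniform sense,
\[
\frac{\bar r_x}{\gamma^2z_x^2}=\frac{A(z_x)}{z_x}-\eta\,\frac{A(z_0)}{z_0}+\epsilon\Bigl(\frac1{z_x}-\frac1{z_0}\Bigr)+o(1).
\]
The right side is negative at $x=a$, and it is positive as long as $A(z_x)/z_x\ge2\eta A(z_0)/z_0$. So with $\Q$-probability tending to one,
\begin{equation}\label{eq:b}
b\le a,\qquad z_b\le1+o_\eta(1),\qquad \bar r_x,\bar\ell_x\le C\gamma^2\text{ for }x\le b,
\end{equation}
where $o_\eta(1)$ denotes a deterministic quantity that vanishes as $\eta\to0$.

\emph{Gains under $\Q$.} Let $k=\lfloor\gamma^{1/5}\rfloor$ and $\epsilon'=\epsilon/(2z_0)$. Recentering remains valid under $\Q$. So the gain from a given cell over $k$ steps within $\ii{0,a}$ is distributed as $X_k$ computed in the biased stacks.

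Consider the event that $X_k>(\rho_c+\epsilon')k$, or that one of the two guides from column $0$ with constant rows $-k$ and $k+1$ reaches a position outside $[-k^3,k^3]$. By Lemma~\ref{lem:guide}(a), this event is determined by at most $3k^4$ instructions. Biasing them multiplies its probability by at most $(1+C/\gamma)^{3k^4}\le2$. For unbiased stacks it fails w.h.p., by Proposition~\ref{prop:conc} and Lemma~\ref{lem:guide}(c). A union bound shows that under $\Q$, w.h.p.\ all gains over $k$ steps from cells with $0\le r,\,r+s\le C\gamma^2$ are at most $(\rho_c+\epsilon')k$.

Let $\mathcal H$ be the event that \eqref{eq:b} holds and that, for each $1\le x\le b$, every path on $\ii{0,x}$ with $0\le r_0\le U$, $s_0\le0$, and $0\le u<\bar u$ has $s_x<t_x$. Since $\epsilon'a+k<\epsilon\gamma$, the bound on gains gives $\Q(\mathcal H)\to1$.

Moreover $\mathcal H\subseteq\mathcal B$. Indeed, on $\mathcal H$, induction and Lemma~\ref{lem:guide}(a) show that a path of the kind excluded by $\mathcal B$ stays below the guide through step $b$. It then has $\ell_b<\bar\ell_b<0$, so it is not nonnegative.

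\emph{The cost.} The event $\mathcal H$ is determined by $\sigma(x)$ and $I_x(1),\dots,I_x(\bar u(x))$ for $1\le x\le b$. On $\mathcal H$, the likelihood ratio $d\Q/d\P$ of these variables is
\[
\prod_{x=1}^bw_{x-1}^{-\bar\ell_{x-1}}w_x^{\bar r_x}\frac{z_x^{\sigma(x)}}{1-\rho+\rho z_x}
=\frac{\mathcal N_b}{\mathcal N_0}\exp\Bigl(\sum_{x=1}^b\alpha(z_x)+O(1)\Bigr),
\]
with rounding errors handled as in Lemma~\ref{lem:mart}. The sum is at most $\gamma A(z_0)+O(1)$. Also $\mathcal N_b\le z_b^{|t_b|}\le e^{o_\eta(1)\gamma}$, and
\[
-\log\mathcal N_0=\frac{U}{\gamma z_0}+\epsilon\gamma\log z_0+O(1)\le\bigl(A(z_0)+o_\eta(1)\bigr)\gamma.
\]
Therefore $\P(\mathcal B)\ge\exp\bigl(-(2A(z_0)+o_\eta(1))\gamma\bigr)$ for large $n$. Since $4A(z_0)\gamma=(\kappa+o_\eta(1))\sqrt n$ for large $n$, the theorem follows from \eqref{eq:square} on letting $\eta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:uniform}, lower bound]
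Fix $0<\epsilon<1/4$. For $\delta$ bounded away from zero only finitely many $n$ are involved, and the bound follows from monotonicity in $\rho$. So let $\delta$ be small, and put $N_0=\lfloor\delta^{-2/(1+\epsilon)}\rfloor$.

Proposition~\ref{prop:conc} gives $\E V_{N_0}^3\le N_0^{3/2+o(1)}$. By Lemma~\ref{lem:good}, there is a good $N_1$ with $N_0\le N_1\le N_0^{1+\epsilon}\le\delta^{-2}$. Set
\[
T=\lfloor N_1^{1-\epsilon}\rfloor,\quad N=N_1-T,\quad K=\lceil\sqrt N\rceil,\quad D=\lceil T^{1/2+\epsilon/4}\rceil,\quad n=\lfloor T^{3/2}\rfloor.
\]
Then $D=o(K)$, $\delta T=o(K)$, $\delta N\le K$, and $n=o(KT)$. As $n\ge c\delta^{-3(1-\epsilon)/(1+\epsilon)}$ and $\epsilon$ is arbitrary, it is enough to show that $\P(m(0)>n)\ge c$.

Let $X^*$ be the largest gain over $N$ steps from the cells $(r,K)_0$ with $0\le r\le n$. By Lemma~\ref{lem:guide}(b), it is independent of $\sigma$, and its law is the same for any $n+1$ consecutive cells of a row and any configuration.

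Apply Lemma~\ref{lem:cone}(b) with $\chi=1/2$ and with $T$ in the role of $n$. It shows that for $\sigma\equiv0$, w.h.p.\ the cell $(25T^2,0)_0$ infects a fixed set of $n+1$ consecutive cells in row $\lfloor\rho_cT\rfloor-10D$ at step $T$. Its gain over $N_1$ steps is then at least this row plus a copy of $X^*$. As $N_1$ is good,
\[
\P(X^*\le\rho_cN+2K)\ge1/8-o(1).
\]
Independently, $Z_N\ge\rho_cN+4K$ with probability bounded away from zero, by the central limit theorem. Let $(r_x,s_x)$ be the cells of $m$. When both events occur, $r_0\le n$ and $s_0\le K$ imply $s_N\le K+X^*-Z_N\le-K$. Thus
\begin{equation}\label{eq:three}
\P\bigl(r_0>n\ \text{ or }\ s_0>K\ \text{ or }\ s_N\le-K\bigr)\ge c.
\end{equation}

We claim that $\P(r_0\le n,\ s_0\le-K)\to0$. W.h.p., for all $x\le T$, we have $Z_x\ge\rho_cx-\delta T-D$, and the gains over $x$ steps from the cells $(r,-K)_0$ with $0\le r\le n$ are at most $\rho_cx+D$. So every path starting from one of these cells has rows less than $-\lfloor K/2\rfloor$ through step $T$. The guide from column $n$ with constant row $-\lfloor K/2\rfloor$ has $\bar r_T<0$ w.h.p., by Lemma~\ref{lem:guide}(c). Such a path therefore has $r_T<0$, which is impossible for $m$.

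By translation and reflection, the events $\{r_N\le n,\ s_N\le-K\}$ and $\{\ell_0\le n,\ s_0>K\}$ also have vanishing probability. So by \eqref{eq:three}, with probability bounded away from zero one of $m(0)$, $m(1)$, $m(N)$ exceeds $n$. These three variables have the same law.
\end{proof}

\subsection{The stationary state}

\begin{proof}[Proof of Theorem~\ref{thm:stationary}]
By the exact sampling theorem of Levine and Liang \cite{LL}, $S_n$ is distributed as the number of particles left after stabilizing $\sigma\equiv1$ on $\ii{1,n}$, with sinks at $0$ and $n+1$. Take $\epsilon<1/4$ and $D=\lceil n^{1/2+\epsilon}\rceil$.

The stabilizing odometer is a path whose first cell is $(0,j)$, where $j\le n$ is the number of particles that exit on the left. So $S_n$ is at most the gain from $(0,j)$. By Proposition~\ref{prop:conc} and a union bound over $j$, w.h.p.\ $S_n\le\rho_cn+D$.

For the other direction, let $K=\lceil(1-\rho_c)n/2\rceil+4D$. By Lemma~\ref{lem:straight}, w.h.p.\ some path starting from $(0,K)$ has rows at least $t_x=\lfloor K-D-(1-\rho_c)x\rfloor$. We have $t_x\ge0$ for $x\le n/2$, and $\sum_{i\le x}t_i\ge Dn$ for $n/2\le x\le n$. By Lemma~\ref{lem:guide}(c), the guide from column $0$ with these rows has $\bar\ell_x\ge0$ for all $x\le n$ w.h.p.

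The path is then nonnegative and has nonnegative inflows, so Lemma~\ref{lem:lap} gives $j\le K$. By symmetry, the same bound holds for the exits on the right. Hence $S_n\ge n-2K\ge\rho_cn-9D$ w.h.p.
\end{proof}

\begin{remark}\label{rmk:obstacle}
The losses of $\epsilon$ in Theorem~\ref{thm:uniform} go back to Proposition~\ref{prop:conc}, which reaches the exponent $1/2$ only in the limit and uses a union bound at each stage. The fluctuations of $X_n$ should in fact be of smaller order than $\sqrt n$, in line with the hyperuniformity conjectured for $S_n$ (see \cite{JJM}). Our argument does not show this. If it holds, we expect $\delta^3m(0)$ to converge in law to a functional of Brownian motion as $\rho\nearrow\rho_c$.
\end{remark}

\end{document}
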